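\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\lra}{\longrightarrow}

\title[Unitary groups over division algebras]{The congruence subgroup problem for\\ unitary groups over division algebras}
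\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Serre's conjecture, that the congruence kernel is finite in $S$-rank at least two, for the special unitary group of any hermitian form in at least four variables over any division algebra with involution of the second kind over a number field. We also show that its group of rational points is simple modulo the centre. Both results follow from stability theorems which hold for a whole family of stabilisation maps at once.
\end{abstract}

\maketitle

\section{Introduction}

The congruence subgroup problem is not usually thought of as a question about stability, but in this note we treat it as one. Serre's conjectural answer to it has been confirmed for most simple groups over number fields, and the largest family of exceptions consists of the anisotropic groups of type $A$ built from a noncommutative division algebra. We will confirm it for the unitary groups of hermitian forms of rank at least 4 over such algebras. The phrasing of our stability statements follows Randal-Williams' study \cite{RW} of general linear groups over Dedekind domains: when there are many objects of rank 1 one should stabilise by all of them, and look for generators and relations of small rank.

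\subsection{Hermitian spaces over a division algebra}

Let $E/F$ be a quadratic extension of number fields, and $D$ be a central division algebra of degree $d$ over $E$, with an involution $*$ inducing the nontrivial automorphism of $E/F$. A \emph{hermitian space} of rank $m$ is an $m$-dimensional right $D$-vector space $V$ with a nondegenerate hermitian form $h$, so $h(x\lambda,y\mu)=\lambda^*h(x,y)\mu$. We write $\U(V)$ for its group of isometries, $\SU(V)$ for the kernel of the reduced norm $\Nrd:\U(V)\to E^\times$, and $G$ for the algebraic group with $G(F)=\SU(V)$. Every simply connected group of outer type $A$ over $F$ has this form.

Let $\cR$ be the set of real places of $F$ which become complex in $E$. For $v\in\cR$, Morita theory identifies $V\otimes_F F_v$ with $\Hom(\bC^d,W_v)$, where $W_v$ is a complex hermitian space of dimension $md$, and $G(F_v)=\SU(W_v)$. We choose the sign of the form on $W_v$ so that its signature $(p_v,q_v)$ has $p_v\geq q_v$. A vector $x\in V$, or the line $xD$, is \emph{positive} if for every $v\in\cR$ it embeds $\bC^d$ as a positive definite subspace of $W_v$.

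\subsection{Earlier results}

Let $S$ be a finite set of places of $F$ containing the archimedean ones, and $\bA^S$ be the ring of adeles away from $S$. Completing $G(F)$ with respect to its $S$-arithmetic subgroups gives a group $\widehat G$, which surjects onto the completion with respect to the $S$-congruence subgroups. The kernel is the \emph{congruence kernel} $C^S(G)$. Following his work with Bass and Milnor \cite{BMS}, Serre \cite{Serre} conjectured that it is finite if
$$\rk_S G:=\sum_{v\in S}\rk_{F_v}G\geq 2$$
and $G$ is isotropic at the finite places of $S$. The last condition will be automatic for us. It is known (see \cite[\S 2]{PrR96} and \cite{PrR10}) that
\begin{equation}\label{eq:central}
\text{if $C^S(G)$ is central in $\widehat G$ then it is finite,}
\end{equation}
and that if $G(F)$ is also perfect then $C^S(G)$ is Pontryagin dual to the \emph{metaplectic kernel}
$$M(S,G):=\ker\big(H^2(G(\bA^S);\bR/\bZ)\to H^2(G(F);\bR/\bZ)\big).$$

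Raghunathan \cite{Rag} proved centrality for isotropic groups. Kneser \cite{Kneser} treated anisotropic spin groups through their action on a quadric, and Rapinchuk \cite{Rap} and Tomanov \cite{Tom} extended his method to many other groups, among them the special unitary groups with $m\geq4$ and $d=1$. Some quaternionic cases are also known. We know of no result covering anisotropic forms over division algebras of arbitrary degree, and the survey \cite{PrR10} records the problem as open for these. It records the same for the Margulis--Platonov conjecture, which in our situation predicts that $G(F)$ is simple modulo its centre. This is usually taken as an input when proving centrality.

If $m\geq4$ and $\cR$ is empty then $V$ is isotropic. We may therefore leave the known cases aside, and \emph{we assume from now on that $d\geq2$ and $\cR\neq\emptyset$}.

\subsection{The congruence subgroup statement}

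Our main result is the following.

\begin{thm}\label{thm:CSP}
Let $V$ have rank $m\geq4$, and suppose that $\rk_SG\geq2$. Then $C^S(G)$ is central in $\widehat G$ and finite, and is Pontryagin dual to $M(S,G)$.
\end{thm}

Together with the results above, this proves Serre's conjecture for all hermitian forms of rank at least 4 over all $D$. For instance, let $p\geq q\geq2$. It shows that a lattice in $\SU(p,q)$ has finite congruence kernel unless the division algebra defining it has degree $p+q$, $\tfrac{p+q}{2}$ or $\tfrac{p+q}{3}$. In Section \ref{sec:Example} we describe a cocompact lattice in $\SU(10,2)$ to which it applies.

We do not assume the Margulis--Platonov conjecture for these groups, but prove it along the way.

\begin{thm}\label{thm:MP}
If $V$ has rank $m\geq4$ then every proper normal subgroup of $\SU(V)$ is central.
\end{thm}

\begin{rem}
We prove nothing for $m\leq3$, for the groups $\mathrm{SL}_1(D)$, or in $S$-rank 1. For the computation of $M(S,G)$ we refer to \cite{PrR96}.
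\end{rem}

\subsection{The stability statements}

In \cite{RW} the sum $\bigoplus_M H_i(\GL(M))$, over all finitely-generated projective modules $M$ over a Dedekind domain, is studied as a module over the algebra $\bigoplus_M H_0(\GL(M))$. It is shown to be presented in bounded rank, and stability for each rank 1 module follows. Hermitian lines over $D$ fall into infinitely many isometry classes, so here too there are many stabilisation maps. We only need degree one, where explicit arguments suffice. For $H_1$ we will find generators in rank 1 and enough relations in rank $\leq2$ to prove the following.

\begin{thm}\label{thm:H1}
If $V$ has rank $m\geq4$ then $\Nrd:H_1(\U(V);\bZ)\to E^\times$ is injective. For every hermitian space $L$ the stabilisation map
$$H_1(\U(V);\bZ)\lra H_1(\U(V\oplus L);\bZ)$$
is an isomorphism.
\end{thm}

Here $L$ is arbitrary, so $V$ may be anisotropic while $V\oplus L$ is isotropic. The second statement is a nonabelian one, about the congruence kernel itself.

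\begin{thm}\label{thm:Kernel}
Let $V$ have rank $m\geq4$, and suppose that $\rk_SG\geq2$. For every positive line $L\subset V$ the stabilisation map
$$C^S(\SU(L^\perp))\lra C^S(\SU(V))$$
is surjective.
\end{thm}

It matters that this holds for every positive line. It implies that $\U(L)$ centralises $C^S(G)$. For a single $L$ one would then have to identify the normal subgroup generated by $\U(L)$, which is a question of Margulis--Platonov type. But it is elementary that the groups $\U(L)$ for all positive $L$ together generate $\U(V)$.

The proof of Theorem \ref{thm:H1} uses G.~E.~Wall's parametrisation of isometries \cite{Wall59}. That of Theorem \ref{thm:Kernel} follows the strategy of \cite{Kneser,Rap,Tom}, which is to show that an orbit on a quadric is open in the congruence topology. There is a new difficulty when $d$ is large: two vectors of $V$ span $2d$ dimensions of $W_v$, and their stabiliser is typically compact. We avoid this by using mixing to find lattice points in suitable regions, a device familiar from \cite{EM}. Related stability theorems are those of Vogtmann \cite{Vogtmann} and Collinet \cite{Collinet} for definite forms over fields and composition algebras, and that of Calegari and Emerton \cite{CE} for the completed homology of $\mathrm{SL}_n$.

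\section{Proof of Theorem \ref{thm:H1}}

From now on $m\geq4$, so $p_v\geq2d$ for all $v\in\cR$.

\subsection{Classical facts}\label{sec:facts}

Positive vectors exist by weak approximation. Let $e$ be one, and $a=h(e,e)$. Replacing $h$ by $a^{-1}h$ and the involution by $x\mapsto a^{-1}x^*a$ changes neither $\U(V)$ nor the set of positive vectors, so we may arrange that $h(e,e)=1$. At $v\in\cR$ we can then identify $D\otimes F_v$ with $M_d(\bC)$ so that $*$ is the conjugate transpose and $h(x,y)=x^*y$. We always use such a normalisation. A tuple of vectors is \emph{regular} if its Gram matrix is invertible. We will use the following.

\begin{enumerate}[(F1)]
\item Let $k$ be $F$ or a completion of it. The image of the reduced norm on the $k$-points of the unitary group is the same for all nonzero hermitian spaces. Two regular tuples of fewer than $m$ vectors in $V\otimes_Fk$ with the same Gram matrix differ by an element of $G(k)$.

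\item An invertible hermitian matrix over $D$ of size less than $m$ is the Gram matrix of a tuple in $V$ if and only if, at each $v\in\cR$, it has at most $p_v$ positive and at most $q_v$ negative eigenvalues.

\item Let $H$ be the special unitary group of a hermitian space of rank $\geq2$. Then $H(F_v)$ is noncompact for all $v\notin\cR$, and has no proper closed subgroup of finite index for any $v$. If $H(F_w)$ is noncompact then $H(F)$ is dense in the adelic points of $H$ away from $w$.

\item An element of $D^\times$ whose reduced norm lies in $F$ is a product of hermitian elements and commutators.
\end{enumerate}

In (F1) the local images are the norm one group of $E\otimes F_v$ if $v$ is not split in $E$, and the group of reduced norms of the local algebra if it is split. The global statement follows from the Hasse principle for torsors under simply connected groups \cite[Theorem 6.6]{PR}. The second sentence is then Witt's theorem, with the reduced norm corrected on the orthogonal complement. Statement (F2) comes from Landherr's classification \cite[Ch.~10, \S6]{Scharlau}. Statement (F3) combines the local classification (using $d\geq2$), the Kneser--Tits conjecture over local fields, and strong approximation \cite[Theorems 7.6 and 7.12]{PR}. Statement (F4) is the vanishing of the reduced unitary Whitehead group over a number field \cite{Wall73,PY}.

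\subsection{Generators}

If $x\in V$ and $\delta\in D$ satisfy $\delta+\delta^*=h(x,x)\neq0$, then
$$\tau_{x,\delta}(u):=u-x\delta^{-1}h(x,u)$$
is an isometry. It fixes $x^\perp$ and sends $x$ to $-x\delta^{-1}\delta^*$. Every nontrivial element of $\U(xD)$ has this form: if it sends $x$ to $x\lambda$, take $\delta=h(x,x)(1-\lambda)^{-1}$.

\begin{lem}\label{lem:Gen}
The subgroups $\U(L)$, for $L\subset V$ a positive line, generate $\U(V)$.
\end{lem}
\begin{proof}
We prove the same for each nondegenerate subspace $V'$ containing a positive vector $e$, by induction on its rank. Rank 1 is trivial. Otherwise choose $u\in V'$ orthogonal to $e$ with $h(u,u)\neq0$. By induction applied to $V'\cap u^\perp$, it suffices to show that the subgroup in question is transitive on $X=\{u'\in V' \mid h(u',u')=h(u,u)\}$.

Let $X_\infty$ be the product over $v\in\cR$ of the corresponding subsets of $V'\otimes F_v$. It is an orbit of a product of real unitary groups, so is connected. The set $X$ is dense in it, as unitary groups satisfy weak approximation by the Cayley transform. Call two points of $X_\infty$ \emph{adjacent} if their difference is positive. This is an open and symmetric relation. Each point $u'$ is adjacent to some other, namely to $u'-2x\,h(x,x)^{-1}h(x,u')$ for a positive $x$ with $h(x,u')$ invertible. The equivalence relation generated by adjacency therefore has open classes, so has a single class. Thus any two points of $X$ are joined by a chain of adjacent points, and by density we may take the chain in $X$.

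Finally, if $u',u''\in X$ are adjacent, put $x=u''-u'$ and $\delta=-h(x,u')$. Then $\delta+\delta^*=h(x,x)$ and $\tau_{x,\delta}(u')=u''$.
\end{proof}

\subsection{Relations}

Write $B=H_1(\U(V);\bZ)$. Let $\omega$ be a square matrix over $D$ of size 1 or 2, such that $\omega+\omega^*$ is positive definite at every $v\in\cR$. Then $\omega$ is invertible, and by (F2) there is a row of vectors $X$ with Gram matrix $\omega+\omega^*$. The formula
$$\tau_{X,\omega}(u):=u-X\omega^{-1}h(X,u)$$
defines an isometry. By Witt's theorem its class $[\omega]\in B$ does not depend on $X$.

Let $\mathbf D=\prod_{v\in\cR}\GL_d(\bC)$, which contains $D^\times$ as a dense subgroup. Let $\cP_\infty\subset\mathbf D$ be the open convex set on which $\delta+\delta^*$ is positive definite, and $\cP=D^\times\cap\cP_\infty$. By Lemma \ref{lem:Gen} the classes $[\delta]$ with $\delta\in\cP$ generate $B$.

\begin{lem}\label{lem:Rel}\mbox{}
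\begin{enumerate}[(i)]
\item If $\omega=\left(\begin{smallmatrix}\alpha&\mu\\ \nu&\delta\end{smallmatrix}\right)$ is as above, then
$$[\alpha]+[\delta-\nu\alpha^{-1}\mu]=[\delta]+[\alpha-\mu\delta^{-1}\nu].$$
\item If $\kappa\in D^\times$ has $\kappa^*=-\kappa$, then $[1+\kappa^{-1}]=[1]+[1+\kappa]$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\tau_{Xg,g^*\omega g}=\tau_{X,\omega}$ for $g\in\GL_2(D)$. If $\nu=0$ then multiplying out gives $\tau_{X,\omega}=\tau_{x_1,\alpha}\tau_{x_2,\delta}$. In general take $g=\left(\begin{smallmatrix}1&-t\\0&1\end{smallmatrix}\right)$ with $t^*=\nu\alpha^{-1}$. Then $g^*\omega g$ is upper triangular with diagonal entries $\alpha$ and $\delta-\nu\alpha^{-1}\mu$, so the left side of (i) is $[\omega]$. Exchanging $x_1$ and $x_2$ shows that the right side is too.

For (ii), choose $x$ with $h(x,x)=2$. Both $\tau_{x,1}\tau_{x,1+\kappa}$ and $\tau_{x,1+\kappa^{-1}}$ fix $x^\perp$ and send $x$ to $x(1+\kappa)^{-1}(1-\kappa)$.
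\end{proof}

\begin{lem}\label{lem:Phi}
There is a homomorphism $\phi:D^\times\to B$ with $\phi(\delta)=[\delta]-[1]$ for $\delta\in\cP$, and $\phi(\kappa)=-[1]$ whenever $\kappa^*=-\kappa$.
\end{lem}
\begin{proof}
Let $Q\subset\cP_\infty$ be compact and $\alpha,\delta\in\cP\cap Q$. Apply Lemma \ref{lem:Rel} (i) with $\nu=t\alpha$ and $\mu=t^{-1}(1-g)\delta$, where $t>0$ is rational and $g\in D^\times$. Its hypothesis holds if $t$ is small and then $g$ is close enough to $1\in\mathbf D$, both depending only on $Q$. For such $g$ we obtain
\begin{equation}\label{eq:local}
[g\alpha]-[\alpha]=[g\delta]-[\delta].
\end{equation}
In particular $\phi(g):=[g]-[1]$ satisfies $\phi(gg')=\phi(g)+\phi(g')$ for $g,g'$ near 1.

Let $\widetilde{\mathbf D}$ be the universal cover of $\mathbf D$, and $\widetilde D$ be the preimage of $D^\times$, which is a dense subgroup. By the monodromy principle the germ of $\phi$ extends to a homomorphism $\phi:\widetilde D\to B$. Explicitly, join 1 to a given element by a path, approximate it by a fine chain $1=g_0,\ldots,g_r$ in $\widetilde D$, and take $\sum\phi(g_{i+1}g_i^{-1})$. Two such chains give the same sum: triangulate a homotopy between them finely, and move its interior vertices into $\widetilde D$.

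The convex set $\cP_\infty$ has a unique lift containing $1$, and we write $\tilde\delta$ for the resulting lift of $\delta\in\cP$. Applying \eqref{eq:local} along the segment from 1 to $\delta$ gives $\phi(\tilde\delta)=[\delta]-[1]$. If $\kappa^*=-\kappa$ then
$$\tilde\kappa:=\widetilde{(1+\kappa)}\cdot\widetilde{(1+\kappa^{-1})}{}^{-1}$$
is a lift of $\kappa$, and $\phi(\tilde\kappa)=-[1]$ by Lemma \ref{lem:Rel} (ii).

It remains to show that $\phi$ vanishes on the kernel of $\widetilde{\mathbf D}\to\mathbf D$. The homomorphisms $\arg\det_v:\widetilde{\mathbf D}\to\bR$ identify this kernel with $(2\pi\bZ)^{\cR}$. If $\kappa$ has eigenvalues $i\lambda_1,\ldots,i\lambda_d$ at $v$, then
$$\arg\det\nolimits_v(\tilde\kappa)=\sum_j\big(\arctan\lambda_j+\arctan\lambda_j^{-1}\big)=\frac\pi2\sum_j\operatorname{sign}\lambda_j.$$
Choose $\theta\in E$ with $\theta^*=-\theta$ and $\theta/i>0$ at all places of $\cR$. Given $v\in\cR$, choose a hermitian $s\in D^\times$ which has exactly one negative eigenvalue at $v$ and is positive definite at the other places of $\cR$. Then $\widetilde{\theta s}\cdot\widetilde{\theta s^{-1}}\cdot\tilde\theta^{-2}$ is a lift of 1. It has $\arg\det$ equal to $-2\pi$ at $v$ and to $0$ elsewhere, so these elements generate the kernel. Its image under $\phi$ is $-[1]-[1]+2[1]=0$.
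\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:H1}]
Let $\theta\in E^\times$ have $\theta^*=-\theta$. For $\delta\in\cP$ we have $[\delta]=\phi(\theta^{-1}\delta)$, so $\phi$ is surjective. For hermitian $s$ we have $\phi(s)=\phi(\theta s)-\phi(\theta)=0$. As $\Nrd(\tau_{x,\delta})=\Nrd(-\delta^{-1}\delta^*)$, the formula
$$\Nrd(\phi(g))=\Nrd(g)^*/\Nrd(g)$$
holds for $g\in\cP$. It then holds for all $g$, because $\mathbf D$ is connected and so $\cP$ generates $D^\times$. Thus if $\Nrd(\phi(g))=1$ then $\Nrd(g)\in F$, and $\phi(g)=0$ by (F4). This proves injectivity. The same applies to $V\oplus L$, and by (F1) the two images in $E^\times$ agree.
\end{proof}

\section{Proof of Theorem \ref{thm:Kernel}}

Fix a positive vector $e$, normalised by $h(e,e)=1$. Using (F1) and (F2), choose $b$ orthogonal to $e$ with $h(b,b)=1$. Let $Y$ be the $F$-variety of vectors with $h(y,y)=1$, which is a homogeneous space for $G$. Fix a compact open subgroup $K=\prod_{v\notin S}K_v$ of $G(\bA^S)$, and let $\Gamma=G(F)\cap K$. Vectors as subscripts denote pointwise stabilisers, as in $G_{e,z}$, $\Gamma_e$ and $K_{v,e}$.

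\begin{prop}\label{prop:Open}
If $N$ is a normal subgroup of finite index in $\Gamma$, then $N\Gamma_e$ contains an $S$-congruence subgroup.
\end{prop}

This implies Theorem \ref{thm:Kernel}. Indeed $C^S(G)$ is the kernel of $\widehat\Gamma\to K$, where $\widehat\Gamma$ is the profinite completion. By the proposition its image in each $\Gamma/N$ lies in that of $\Gamma_e$, so it is contained in the image of $\widehat{\Gamma_e}\to\widehat\Gamma$. An element of $\widehat{\Gamma_e}$ mapping into $C^S(G)$ has trivial image in $K_e\subset K$, so lies in $C^S(G_e)$.

We fix $N$ for the rest of this section. The plan is to choose $z\in Ne$, and then for suitable $y\in\Gamma e$ to find a vector $y'\in\Gamma_ey\cap\Gamma_ze$. If $c=h(e,z)$ and $\beta=h(e,y)$, then the triple $e,z,y'$ must have Gram matrix
$$\Gr(c,\beta):=\begin{pmatrix}1&c&\beta\\c^*&1&c^*\\ \beta^*&c&1\end{pmatrix}.$$

\subsection{The real places}

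Call $v\in\cR$ \emph{large} if $q_v>d$, and \emph{small} otherwise. At a small place $p_v\geq3d$. We choose places $w_1,w_2\in S$ as follows. If $S$ contains a place which is not small (in particular, if it contains one outside $\cR$), let $w_1=w_2$ be such a place. Otherwise $\sum_{v\in S}q_v=\rk_SG\geq2$, and we take either $w_1=w_2$ with $q_{w_1}\geq2$, or $w_1\neq w_2$ with $q_{w_1},q_{w_2}\geq1$.

\begin{defn}
Let $w\in\{w_1,w_2\}$. An element $\beta\in D$ is \emph{$w$-admissible} if its image in $M_d(\bC)$ at each $v\in\cR$ satisfies the following.
\begin{enumerate}[(i)]
\item If $v$ is large, $2+\beta+\beta^*$ is negative definite.
\item If $v$ is small and $v\neq w$, the operator norm of $\beta$ is less than $\frac13$.
\item If $v$ is small and $v=w$, then $\beta$ is the sum of a matrix of norm less than $\frac13$ and a matrix of rank at most 1.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:Real}
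Let $z,y\in Y(F)$ be such that $c=h(e,z)$ is $w_1$-admissible and $\beta=h(e,y)$ is $w_2$-admissible. Suppose that the pairs $e,z$ and $e,y$ are regular and that $\Gr(c,\beta)$ is invertible. Then
\begin{enumerate}[(i)]
\item $G_{e,z}(F_{w_2})$ and $G_{e,y}(F_{w_1})$ are noncompact, and
\item there is a $y'\in V$ such that $e,z,y'$ has Gram matrix $\Gr(c,\beta)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i) it is enough by symmetry to consider $G_{e,z}$ at $w=w_2$. If $w\notin\cR$ use (F3). If $w$ is large then $e$ is positive definite and $e+z$ is negative definite at $w$. So they span a subspace of signature $(d,d)$, whose complement has signature $(p_w-d,q_w-d)$ and is indefinite. If $w$ is small then the Gram matrix of $e,z$ has no negative eigenvalue at $w$ when $w_1\neq w_2$, and at most one when $w_1=w_2$. In either case the complement has a negative direction, and it has at least $p_w-2d>0$ positive ones.

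For (ii), by (F1) and (F2) it suffices to bound the signature of $\Gr(c,\beta)$ at each $v\in\cR$. Write $e,z,y'$ for the basis in which this matrix is expressed. Let $v$ be large. On $z$ and $y'-e$ the form is $\mathrm{diag}(1,2-\beta-\beta^*)$, which is positive definite, and on $e+z$ it is negative definite. So the signature is $(2d,d)$, while $p_v\geq2d$ and $q_v>d$.

Let $v$ be small. There are at most $3d\leq p_v$ positive eigenvalues. If $c$ and $\beta$ have norm less than $\frac13$ then $\Gr(c,\beta)$ is positive definite. Adding a matrix $\mu\nu^*$ of rank 1 to $c$ adds $\xi\eta^*+\eta\xi^*$ to $\Gr(c,\beta)$, for the column vectors $\xi=(\mu,0,\mu)$ and $\eta=(0,\nu,0)$. This creates at most one negative eigenvalue, and so does adding a matrix of rank 1 to $\beta$. The number of negative eigenvalues is therefore at most $\#\{i \mid w_i=v\}\leq q_v$.
\end{proof}

Let $M=N\cap G_b(F)$, and $\overline M$ be its closure in $G_b(\bA^S)$. The group $G_b$ is noncompact at $w_1$ and $w_2$, so $\overline M$ is open by (F3).

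\begin{lem}\label{lem:Move}
Let $w\in\{w_1,w_2\}$, let $y\in Y(F)$ be such that the pair $b,y$ is regular, and let $O\subset\overline M$ be open and nonempty. Then there is an $n\in M\cap O$ such that $h(e,ny)$ is $w$-admissible.
\end{lem}
\begin{proof}
The group $M$ is a lattice in $J=\prod_{v\in S}G_b(F_v)\times\overline M$. By strong approximation the closure of $G_b(F_w)M$ has finite index in $J$. By (F3) it then contains each factor $G_b(F_v)$, so is all of $J$. Hence $G_b(F_w)$ acts ergodically on $J/M$, and by the Howe--Moore theorem \cite{HM} the action is mixing. In particular:
\begin{enumerate}
\item[($*$)] if $g_t\to\infty$ in $G_b(F_w)$ and $O_1,O_2\subset J$ are open and nonempty, then $M$ meets $O_1g_tO_2$ for all large $t$.
\end{enumerate}
Put $f(g)=h(e,gy)$. By ($*$) it suffices to find, for each $v\in\cR\setminus\{w\}$, a nonempty open subset of $G_b(F_v)$ on which $f$ satisfies the condition at $v$. If $w\in\cR$ we must also find $g_t\to\infty$ and nonempty open sets $O_1,O_2\subset G_b(F_w)$ such that $f$ satisfies the condition at $w$ on $O_1g_tO_2$ for large $t$.

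Fix $v\in\cR$, and let $W'\subset W_v$ be the orthogonal complement of the image of $b$. It has signature $(p_v-d,q_v)$, and $G_b(F_v)=\SU(W')$. The projection $y'':\bC^d\to W'$ of $y$ is injective with nondegenerate image, and $f(g)=e^*gy''$.

Suppose $v$ is small. The complement of $y''$ in $W'$ has positive index at least $p_v-2d\geq d$, so by Witt's theorem there is a $g\in\SU(W')$ with $f(g)=0$. Choose neighbourhoods $O_1$ of $1$ and $O_2$ of $g$ such that $\|f\|<\frac13$ on $O_1O_2$. If $v=w$ then $W'$ contains a nonzero isotropic vector $\xi$, and we take $g_t=1+it\xi\xi^*$. As $g_t-1$ has rank 1, the matrix $f(k_1g_tk_2)-f(k_1k_2)$ has rank at most 1, as required.

Suppose $v$ is large. Then $W'$ has Witt index at least $d$, so there are $\xi,\eta:\bC^d\to W'$ with $\xi^*\xi=\eta^*\eta=0$ and $\eta^*\xi=1$. Let $g_t\in\SU(W')$ act by $t$ on $\xi$, by $t^{-1}$ on $\eta$, and trivially on their orthogonal complement. As $t\to\infty$,
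$$t^{-1}f(k_1g_tk_2)\lra(e^*k_1\xi)(\eta^*k_2y''),$$
locally uniformly in $k_1,k_2$. Both factors are invertible for suitable $k_1,k_2\in\SU(W')$, as this group is Zariski dense in $\mathrm{SL}(W')$. Since $\dim W'>2d$, the stabiliser in $\SU(W')$ of the image of $\xi$ acts on that image through all of $\GL_d(\bC)$. We may therefore adjust $k_1$ to make the limit equal to $-1$. If $O_1,O_2$ are small neighbourhoods of $k_1,k_2$, then $2+f+f^*$ is negative definite on $O_1g_tO_2$ for all large $t$. This deals with both $v=w$ and $v\neq w$.
\end{proof}

Regularity of the pair $e,ge$ is a nonempty Zariski open condition on $g\in G_b$, so holds on a nonempty open subset of $\overline M$. Applying Lemma \ref{lem:Move} with $y=e$, we find and now fix a vector
$$z\in Ne\quad\text{such that $e,z$ is regular and $c:=h(e,z)$ is $w_1$-admissible.}$$

\subsection{The finite places}

Choose a nonempty finite set of places $\Sigma$, disjoint from $S$, so large that $\overline M$ contains $\prod_{v\notin S\cup\Sigma}K_{v,b}$ and the following holds at each $v\notin S\cup\Sigma$. We call these places \emph{good}.
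\begin{enumerate}[(a)]
\item The place $v$ is odd and unramified in $E$. Write $R=\cO_E\otimes_{\cO_F}\cO_v$.
\item There is a unimodular hermitian $R$-module $W$ of rank $md$ with $V\otimes F_v=\Hom_R(R^d,W)\otimes F_v$, such that $h(x,y)=x^*y$ and $K_v=\SU(W)$.
\item The vectors $e,b,z$ lie in $\Hom_R(R^d,W)$, and the Gram matrix of $e,z$ is invertible over $R$.
\end{enumerate}
Call a map out of $R^d$ \emph{primitive} if it is a split injection. This is the case if its Gram matrix is invertible over $R$.

\begin{lem}\label{lem:Witt}
Let $W'$ be a unimodular hermitian $R$-module of rank $n\geq2d$.
\begin{enumerate}[(i)]
\item Every hermitian $d\times d$ matrix over $R$ is $x^*x$ for a primitive $x:R^d\to W'$.
\item The image of any $x:R^d\to W'$ lies in a unimodular summand of rank $2d$.
\item If $n>2d$, two primitive maps $R^d\to W'$ with the same Gram matrix differ by an element of $\SU(W')$.
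\end{enumerate}
\end{lem}
\begin{proof}
Unimodular hermitian $R$-modules are determined by their rank, so $W'$ has a hyperbolic summand $R^d\oplus R^d$. A hermitian matrix $a$ is realised there by $u\mapsto(u,au/2)$, proving (i). By Witt's theorem over semilocal rings \cite{Reiter}, an isometry between free direct summands of $W'$ extends to $W'$. The image of any $x$ lies in a free summand of rank $d$, which can thus be moved into the hyperbolic summand, proving (ii). For (iii), apply Witt's theorem and correct the determinant on the complement of the summand given by (ii).
\end{proof}

Write $\pi$ for the orthogonal projection onto $e^\perp$. For $v\notin S$ and $y\in K_ve$ put
$$\Omega_v(y):=K_{v,e}\,y\cap K_{v,z}\,e.$$

\begin{lem}\label{lem:Good}
Let $v$ be good and $y\in K_ve$.
\begin{enumerate}[(i)]
\item If $\pi(y)$ is primitive then $\Omega_v(y)\neq\emptyset$. It contains every $y':R^d\to W$ with $\pi(y')$ primitive for which $e,z,y'$ has Gram matrix $\Gr(c,h(e,y))$.
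\item There is a $k\in K_{v,b}$ such that $\pi(ky)$ is primitive.
\item If $h(b,y)$ is invertible over $R$ then $\pi(ky)$ is primitive for all $k\in K_{v,b}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $y'$ be as in (i). Then $\pi(y)$ and $\pi(y')$ are primitive with the same Gram matrix, and $h(e,y)=h(e,y')$. The complement of $e$ has rank $(m-1)d>2d$, so $y'\in K_{v,e}y$ by Lemma \ref{lem:Witt} (iii). The projections of $y'$ and $e$ to $z^\perp$ both have the invertible Gram matrix $1-cc^*$, so $y'\in K_{v,z}e$ in the same way. To construct such a $y'$, let $y^0$ be the vector in the span of $e,z$ with $h(e,y^0)=h(e,y)$ and $h(y^0,z)=c$, which is integral by (c). The complement of $e,z$ is unimodular of rank $(m-2)d\geq2d$, so it receives a primitive map $u$ with $h(u,u)=1-h(y^0,y^0)$. Take $y'=y^0+u$.

For (ii), the projection of $y$ to $b^\perp$ lies in a unimodular summand of rank $2d$, whose complement in $b^\perp$ has rank $(m-3)d\geq d$. So there is an integral $e'$ orthogonal to $b$ and $y$ with $h(e',e')=1$. Choose $k\in K_{v,b}$ with $ke'=e$. Then $\pi(ky)=ky$, which is primitive.

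For (iii), note that $h(b,\pi(ky))=h(b,y)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Open}}

Consider the morphism
$$\psi:G_e\times G_z\lra Y,\qquad(g,g')\longmapsto gg'e.$$
At a good place, its image contains each $y\in K_ve$ with $\pi(y)$ primitive, by Lemma \ref{lem:Good} (i). These form an open subset of $Y(F_v)$ containing $z$, so $\psi$ is dominant and hence generically smooth. For $v\in\Sigma$ it is therefore a submersion at some point of the Zariski dense set $K_{v,e}\times K_{v,z}$. So there is a nonempty open subset
$$O_v\subset Y(F_v)\quad\text{with}\quad O_v\subset K_{v,e}K_{v,z}\,e.$$
We shrink it so that for all $y\in O_v$:
\begin{enumerate}
\item[($\dagger$)] $h(b,y)$ and $\Gr(c,h(e,y))$ are invertible, and the pairs $b,y$ and $e,y$ are regular.
\end{enumerate}
This is possible as each of these is a nonempty Zariski open condition on $Y$. For the second, take $y=zc^*+u$ over $\overline F$, with $u$ orthogonal to $e,z$ and $h(u,u)=1-cc^*$. For the others take $y=b$ or $y=e$.

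\begin{lem}\label{lem:Orbit}
If $y\in\Gamma e$ lies in $O_v$ for all $v\in\Sigma$, then $y\in Ne$.
\end{lem}
\begin{proof}
We first improve $y$ within its $N$-orbit. Let $\Sigma'$ be the set of good places at which $h(b,y)$ is not invertible over $R$, which is finite by ($\dagger$). Consider the $n\in\overline M$ such that $ny\in O_v$ for $v\in\Sigma$ and $\pi(ny)$ is primitive for $v\in\Sigma'$. They form an open set. It is nonempty, as we may take the component of $n$ from Lemma \ref{lem:Good} (ii) at the places of $\Sigma'$, and take it to be 1 elsewhere. By Lemma \ref{lem:Move} this set contains an $n\in M$ with $h(e,ny)$ $w_2$-admissible. Replace $y$ by $ny$, and put $\beta=h(e,y)$.

By Lemma \ref{lem:Good} (iii), $\pi(y)$ is now primitive at every good place. So $\Omega_v(y)\neq\emptyset$ for every $v\notin S$: by Lemma \ref{lem:Good} (i) if $v$ is good, and by the choice of $O_v$ if $v\in\Sigma$. Moreover ($\dagger$) still holds, so Lemma \ref{lem:Real} applies.

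Let $Z$ be the variety of vectors $y'$ such that $e,z,y'$ has Gram matrix $\Gr(c,\beta)$. By Lemma \ref{lem:Real} (ii) there is a point $y'_0\in Z(F)$, and by (F1) the group $G_{e,z}(F_v)$ is transitive on $Z(F_v)$. The set $\Omega_v(y)$ is contained in $Z(F_v)$ and is $K_{v,e,z}$-invariant. It is open there, since by (F1) the orbits $K_{v,e}y$ and $K_{v,z}e$ are open in the subsets of $Y(F_v)$ defined by $h(e,-)=\beta$ and $h(-,z)=c$. It contains $y'_0$ for almost all $v$, by Lemma \ref{lem:Good} (i) and the regularity of $e,y$. By Lemma \ref{lem:Real} (i) the group $G_{e,z}$ has strong approximation with respect to $S$, so there is a $y'\in G_{e,z}(F)y'_0$ lying in $\Omega_v(y)$ for all $v\notin S$.

Thus $y'=ky$ for some $k\in K_e$. By (F1) we also have $y'=gy$ for some $g\in G_e(F)$. Then $g^{-1}k\in G_{e,y}(\bA^S)$, and by Lemma \ref{lem:Real} (i) the group $G_{e,y}$ has strong approximation too. So $g^{-1}k\in\gamma K_{e,y}$ for some $\gamma\in G_{e,y}(F)$. It follows that $g\gamma\in\Gamma_e$, and $y'=g\gamma y\in\Gamma_ey$. The same argument with the pair $z,e$ in place of $e,y$ gives $y'\in\Gamma_ze$.

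Finally, $N\Gamma_e$ is a group because $N$ is normal in $\Gamma$. As $z=ne$ for some $n\in N$, this group contains $\Gamma_z=n\Gamma_en^{-1}$. Hence $y\in\Gamma_e\Gamma_ze\subset N\Gamma_ee=Ne$.
\end{proof}

By strong approximation $\Gamma$ is dense in $K$, so there is a $\gamma_0\in\Gamma$ with $\gamma_0e\in O_v$ for all $v\in\Sigma$. There is then an $S$-congruence subgroup $\Gamma'\subset\Gamma$ with $\gamma_0\Gamma'e\subset O_v$ for all $v\in\Sigma$. By Lemma \ref{lem:Orbit} we have $\gamma_0\Gamma'\subset N\Gamma_e$, and hence $\Gamma'\subset N\Gamma_e$. This proves Proposition \ref{prop:Open}, and with it Theorem \ref{thm:Kernel}.

\section{Application to the congruence subgroup problem: Proof of Theorems \ref{thm:CSP} and \ref{thm:MP}}

\begin{proof}[Proof of Theorem \ref{thm:MP}]
By a theorem of Margulis (see \cite[\S9.1]{PR}), a noncentral normal subgroup $N$ of $G(F)$ has finite index. We must show that $N=G(F)$. Choose $S$ to contain a finite place, so that $\rk_SG\geq2$.

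Let $N'$ be any normal subgroup of finite index in $G(F)$, and $e$ be a positive vector. By (F3), $N'$ is dense in $G(\bA^S)$. By Proposition \ref{prop:Open} the group $N'G_e(F)$ contains a congruence subgroup, so it is closed in the congruence topology. Therefore $G(F)=N'G_e(F)$.

Given $\tau\in\U(eD)$, apply this to $N'=N\cap\tau^{-1}N\tau$. As $\tau$ commutes with $G_e(F)$, we find that $\tau g\tau^{-1}\in Ng$ for all $g\in G(F)$. By Lemma \ref{lem:Gen} the same then holds for every $\tau\in\U(V)$. Thus $N$ is normal in $\U(V)$, and $\SU(V)/N$ is central in $\U(V)/N$.

Let $L$ and $L'$ be orthogonal nondegenerate lines in $V$. By (F1),
$$\U(V)=\U(L)\SU(V)=\U(L')\SU(V).$$
As $\U(L)$ and $\U(L')$ commute, $\U(V)/N$ is abelian. By Theorem \ref{thm:H1} the commutator subgroup of $\U(V)$ is $\SU(V)$, so $N=\SU(V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CSP}]
Conjugation by an element of $\U(V)$ is an $F$-automorphism of $G$, so extends to a continuous automorphism of $\widehat G$. If $L$ is a positive line then $\U(L)$ fixes $\SU(L^\perp)$ pointwise, and so fixes its closure in $\widehat G$ pointwise. By Theorem \ref{thm:Kernel} this closure contains $C^S(G)$. By Lemma \ref{lem:Gen}, the whole of $\U(V)$ therefore acts trivially on $C^S(G)$. In particular the dense subgroup $G(F)\subset\widehat G$ centralises $C^S(G)$, which is thus central. It is finite by \eqref{eq:central}. The group $G(F)$ is perfect by Theorem \ref{thm:MP}, so $C^S(G)$ is dual to $M(S,G)$.
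\end{proof}

\section{An example}\label{sec:Example}

Let $F=\bQ$ and $E=\bQ(\sqrt{-7})\subset\bQ(\zeta)$, with $\zeta$ a primitive seventh root of unity. Put $\lambda=\frac{-1+\sqrt{-7}}2$, and let $D$ be the cyclic algebra generated by $\bQ(\zeta)$ and an element $\Pi$ subject to
$$\Pi\zeta\Pi^{-1}=\zeta^2,\qquad\Pi^3=\lambda/\bar\lambda.$$
The prime $(\lambda)$ is inert in $\bQ(\zeta)$ and $\lambda/\bar\lambda$ has valuation 1 there, so $D$ is a division algebra of degree 3. The formulas $\zeta^*=\zeta^{-1}$ and $\Pi^*=\Pi^{-1}$ define an involution of the second kind, which at the real place is the conjugate transpose on $M_3(\bC)$.

The hermitian element $t=\zeta+\zeta^{-1}$ has eigenvalues $2\cos\frac{2\pi j}7$ for $j=1,2,3$, of which two are negative. So $V=\langle1,1,1,t\rangle$ has $G(\bR)=\SU(10,2)$. A nonzero isotropic vector of $V$ would give a totally isotropic 3-plane in $W_\infty$, and there is none. Thus $G$ is anisotropic, and its arithmetic subgroups are cocompact lattices in $\SU(10,2)$. By Theorem \ref{thm:CSP} with $S=\{\infty\}$ their congruence kernel is finite.

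Both features of the proof are visible here. The positive lines $\langle\ell\rangle$, for $\ell$ a prime inert in $E$, have distinct discriminants $\ell^3\in\bQ^\times/N_{E/\bQ}(E^\times)$, so there are infinitely many stabilisation maps to consider. And for a regular pair $e,z\in Y(\bQ)$, the group $G_{e,z}(\bR)$ is compact as soon as $h(e,z)$ has two singular values greater than 1. Lemma \ref{lem:Move} provides, inside the orbit of any arithmetic subgroup, vectors $z$ for which it has at most one.

\end{document}
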